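\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\Gb}{\overline{G}}
\newcommand{\Gamb}{\overline{\Gamma}}
\def\co{\colon\thinspace}

\begin{document}

\title[Towers of rational homology spheres]{Towers of rational homology spheres\\ and their Galois groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
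Cooper and Long proved that every finite group is the deck group of a
cover of one rational homology $3$--sphere by another. We solve the
corresponding problem for infinite towers of covers. The finite
quotients of a finitely presented group can be realized all at once,
over a single closed hyperbolic $3$--manifold, if and only if its
subgroups of finite index have finite abelianization. A compact
$p$--adic Lie group is the Galois group of such a tower if and only if
its Lie algebra is perfect. Both results rest on a surgery theorem:
every finitely presented group is the image of a closed hyperbolic
$3$--manifold group under a map which induces an isomorphism on first
cohomology with all unitary coefficients. It also follows that every
non-negative real number is an $L^2$--Betti number of a regular cover
of a closed hyperbolic $3$--manifold.
\end{abstract}
\maketitle

\section{Introduction}

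A standard way to find homology in the finite covers of a
$3$--manifold is to map its fundamental group onto a better understood
group $\Gamma$, and to pull cohomology classes back from subgroups of
$\Gamma$. One might hope to get more than one puts in. Perhaps
Poincar\'e duality forces some of these covers to have extra rational
homology, provided that there are infinitely many of them and that
$\Gamma$ is complicated enough. The extreme case of this question
asks which groups can be Galois groups of infinite towers of rational
homology spheres.

For finite groups the answer is a theorem of Cooper and Long
\cite{CL00}: they all can. Let us recall the idea. One starts from any
regular cover with the desired deck group, chooses curves downstairs
which lift to closed curves upstairs, and performs surgery along them.
The surgery lifts to the cover. For each irreducible representation of
the deck group a determinant has to be non-zero, and this excludes
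only finitely many slopes.

An infinite group will usually have infinitely many irreducible
representations with finite image, and a single manifold has to serve
for all of them. A generic choice of slope no longer suffices. The
best known infinite towers were indeed found in quite another way, by
Calegari--Dunfield \cite{CD06} and Boston--Ellenberg \cite{BE06}, and
their Galois groups are special $p$--adic Lie groups of dimension
three.

In this paper we return to surgery, and replace genericity by
positivity. Three definitions will let us state the outcome.
Three--manifolds are connected and oriented throughout, and unitary
representations may be infinite dimensional.

\begin{defn}[Tight epimorphism]
An epimorphism of groups $\rho\co\pi\to\Gamma$ is \emph{tight} if
$\rho^*\co H^1(\Gamma;V)\to H^1(\pi;V)$ is an isomorphism for every
unitary representation $V$ of $\Gamma$.
\end{defn}

\begin{defn}[Tower of rational homology spheres]
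A \emph{tower of rational homology spheres with Galois group $G$}
consists of a profinite group $G$, a closed $3$--manifold $M$, and a
homomorphism $\pi_1M\to G$ with dense image, such that the cover of
$M$ determined by each open subgroup of $G$ is a rational homology
sphere. The tower is \emph{hyperbolic} if $M$ is.
\end{defn}

This is the same thing as a sequence $M\leftarrow M_1\leftarrow
M_2\leftarrow\cdots$ of rational homology spheres, each a finite
regular cover of $M$, whose deck groups have inverse limit $G$.

\begin{defn}[FAb]
A group is \emph{FAb} if each of its subgroups of finite index has
finite abelianization. For a profinite group we use open subgroups and
topological abelianizations.
\end{defn}

\subsection*{The surgery theorem}

Our first result says that duality never forces extra homology.

\begin{thm}\label{T:tight}
For every finitely presented group $\Gamma$ there are a closed
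hyperbolic $3$--manifold $M$ and a tight epimorphism
$\rho\co\pi_1M\to\Gamma$. If $H_1(\Gamma;\Z)$ is torsion-free, they
can be chosen so that $\rho$ also induces an isomorphism
$H_1(M;\Z)\to H_1(\Gamma;\Z)$.
\end{thm}

In particular $M$ can be an integer homology sphere when $\Gamma$ is
perfect. The proof, in Section \ref{S:surgery}, is by surgery along a
link which spells out the relators of $\Gamma$.

\subsection*{Galois groups of towers}

Theorem \ref{T:tight} removes all of the topology from our problem.

\begin{thm}\label{T:criterion}
For a profinite group $G$ the following are equivalent.
\begin{enumerate}
\item $G$ is the Galois group of a tower of rational homology spheres.
\item $G$ is the Galois group of a hyperbolic tower of rational
homology spheres.
\item There are a finitely presented group $\Lambda$ and a
homomorphism $\Lambda\to G$ with dense image, under which the preimage
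of every open subgroup has finite abelianization.
\end{enumerate}
\end{thm}

For discrete groups we get the following extension of the theorem of
Cooper and Long.

\begin{cor}\label{C:FAb}
A finitely presented group $\Gamma$ is FAb if and only if there are a
closed hyperbolic $3$--manifold $M$ and an epimorphism
$\pi_1M\to\Gamma$ such that every subgroup of finite index in $\Gamma$
determines a cover of $M$ which is a rational homology sphere.
\end{cor}

For example, taking $\Gamma=SL_d(\Z)$ with $d\geq3$ in Theorem
\ref{T:tight} gives one hyperbolic integer homology sphere which has,
for every $n$, a regular cover with deck group $SL_d(\Z/n)$ and with
$b_1=0$. Every discrete group with property (T) is a quotient of a
finitely presented one \cite{Sha00}, so every profinite group with a
dense subgroup having property (T) occurs as well.

Among $p$--adic Lie groups, the class to which the examples of
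\cite{CD06,BE06} belong, the criterion can be made explicit.

\begin{thm}\label{T:padic}
A compact $p$--adic Lie group with Lie algebra $\g$ is the Galois
group of a hyperbolic tower of rational homology spheres if and only
if $[\g,\g]=\g$.
\end{thm}

The case $\g=0$ is that of finite groups. Theorem \ref{T:padic} is
proved in Section \ref{S:padic}. Some work is needed beyond Theorem
\ref{T:criterion}, because $\g$ is not assumed to be defined over a
number field, and because $S$--arithmetic groups with a unipotent
radical need not be finitely presented.

\subsection*{Relation to earlier work}

The question answered here is implicit in the papers above, rather
than taken from a problem list. For finite deck groups much more than
\cite{CL00} is now known. Bartel and Page \cite{BP19} realize every
rational representation as the homology of a regular cover, and Sawin
and Wood \cite{SW24} determine which finite sets of conditions on
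finite quotients a $3$--manifold group can satisfy. These results
control finitely many covers at a time.

The earlier infinite families known to us come from special groups.
Besides \cite{CD06,BE06} there are the towers of Baker, Boileau and
Wang \cite{BBW01} and the dihedral families of Lin and Lipnowski
\cite{LL24}. The argument of Boston and Ellenberg works when the whole
pro--$p$ completion of $\pi_1M$ is analytic, and results of Calegari
and Emerton \cite{CE11} on mod $p$ homology confine this situation to
dimension at most three. In one respect the towers of \cite{CD06,BE06}
are better than ours: they exhaust the fundamental group, so that the
injectivity radius tends to infinity. We make no such claim.

The closest construction is that of Zung \cite{Zun24}, who turns
expanding $2$--complexes into expanding $3$--manifolds by Dehn
surgery. Theorem \ref{T:tight} needs no expansion or spectral gap.
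Its group-theoretic counterpart is the version of the Rips
construction due to Ollivier and Wise \cite{OW07}, in which a word
hyperbolic group maps onto $\Gamma$ with a kernel having property (T).
Such a map is automatically tight, but infinite subgroups of
hyperbolic $3$--manifold groups never have property (T).

Two classical devices enter the proof. We adjust equivariant linking
numbers by adding clasps, as in Levine's realization of Alexander
polynomials \cite{Lev65}. We make a manifold hyperbolic by exchanging
a handlebody for a homology handlebody, following Livingston
\cite{Liv81} and Myers \cite{Mye83,Mye93}.

\subsection*{Loose ends}

Section \ref{S:loose} collects three short complements. First, the
criterion of Theorem \ref{T:criterion} cannot be weakened to the
requirement that $G$ be finitely generated and FAb. Second, we
determine the rational homology of finite regular covers of integer
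homology spheres. Cheetham-West and Le \cite{CWL26} recently drew
attention to restrictions on the first Betti numbers of such covers,
and gave an example with $b_1=4$. It turns out that every value occurs
except $1$, $2$ and $3$. Third, we find which finitely presented
groups are deck groups of $L^2$--acyclic covers of closed
$3$--manifolds, and we transfer the solution of Atiyah's problem on
irrational $L^2$--Betti numbers \cite{Aus13,Gra14,PSZ15} to hyperbolic
manifolds of dimension three, the lowest dimension possible.

\subsection*{Some remaining questions}
\begin{itemize}
\item Which profinite groups are Galois groups of towers of rational
homology spheres for which $\pi_1M\to G$ is injective?
\item Does every finitely presented FAb pro--$p$ group satisfy the
criterion of Theorem \ref{T:criterion}?
\item Can the Heegaard genus of $M$ in Theorem \ref{T:tight} be
bounded in terms of the number of generators of $\Gamma$ alone?
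\end{itemize}

\section{Cocycles and covering spaces}\label{S:cocycles}

Here we fix notation, and deduce Theorem \ref{T:criterion} and
Corollary \ref{C:FAb} from Theorem \ref{T:tight}.

For a representation $V$ of a group $\pi$, write $Z^1(\pi;V)$ for the
space of \emph{cocycles}, the maps $c\co\pi\to V$ satisfying
$c(ab)=c(a)+a\,c(b)$. Every cocycle satisfies
\begin{equation}\label{E:conj}
c(aba^{-1})=a\,c(b)+(1-aba^{-1})\,c(a).
\end{equation}
So if a normal subgroup $K$ acts trivially on $V$, then $c|_K$ is a
homomorphism which is equivariant for conjugation. If $c$ vanishes on
a set of normal generators of such a $K$, then it vanishes on $K$ and
descends to $\pi/K$. It follows that an epimorphism
$\rho\co\pi\to\Gamma$ is tight exactly when every cocycle of $\pi$
with values in a unitary representation of $\Gamma$ vanishes on
$\ker\rho$. In that case $Z^1(\Gamma;V)=Z^1(\pi;V)$.

\begin{lem}\label{L:betti}
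Let $\rho\co\pi_1M\to\Gamma$ be tight, let $\Delta$ have finite index
in $\Gamma$, and let $M_\Delta$ be the cover with fundamental group
$\rho^{-1}(\Delta)$. Then $\rho$ induces an isomorphism
$H_1(M_\Delta;\Q)\to H_1(\Delta;\Q)$.
\end{lem}

\begin{proof}
The map is onto. The permutation representation $V=\C[\Gamma/\Delta]$
is unitary, so Shapiro's lemma gives
\[
H^1(M_\Delta;\C)\cong H^1(\pi_1M;V)\cong H^1(\Gamma;V)\cong
H^1(\Delta;\C).\qedhere
\]
\end{proof}

Corollary \ref{C:FAb} follows: one direction is Theorem \ref{T:tight}
together with this lemma, and the other holds because
$H_1(M_\Delta)\to H_1(\Delta)$ is onto for any epimorphism.

\begin{proof}[Proof of Theorem \ref{T:criterion}]
Clearly (2) implies (1), and (1) implies (3) with $\Lambda=\pi_1M$.
Given (3), apply Theorem \ref{T:tight} to $\Lambda$. By Lemma
\ref{L:betti} the composite $\pi_1M\to\Lambda\to G$ is a hyperbolic
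tower of rational homology spheres.
\end{proof}

\section{The surgery construction}\label{S:surgery}

The proof of Theorem \ref{T:tight} has three steps. We draw the
relators of $\Gamma$ as a link and add clasps until a certain matrix
becomes positive. We then check that surgery on this link gives a
tight epimorphism. Finally we make the manifold hyperbolic.

\subsection{Preparations}

\subsubsection{The relator link}

Fix a presentation
\[
\Gamma=\langle x_1,\ldots,x_g\mid r_1,\ldots,r_m\rangle
\]
with $g,m\geq1$, and let $F$ be the free group on the $x_i$. Let
$\epsilon\co\Z F\to\Z$ be the augmentation, and let $a\mapsto\bar a$
be the linear involution of $\Z F$ which inverts group elements. Let
$J$ be the $m\times g$ matrix of Fox derivatives,
$J_{ji}=\partial r_j/\partial x_i$. Nielsen moves on the generators
and on the relators realize all integral column and row operations on
the exponent sum matrix $\epsilon(J)$. We may therefore assume that
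$\epsilon(J)$ is in Smith normal form.

Let $D$ be a planar disc with $g$ holes, and let
$\alpha_1,\ldots,\alpha_g$ be disjoint co-oriented arcs which cut it
into a disc. Recording the crossings of a loop with these arcs
identifies $\pi_1D$ with $F$. Let $Y$ be the double of the handlebody
$D\times[0,1]$, with base point on the top face $D\times\{1\}$. Then
$Y$ is a connected sum of $g$ copies of $S^1\times S^2$, and
$\pi_1Y=F$. The double of $\alpha_i\times[0,1]$ is a sphere
$S_i\subset Y$.

A \emph{relator link} is an oriented, integer--framed link
$L=L_1\cup\cdots\cup L_m$ in the interior of $D\times[0,1]$, given by
a diagram on $D$ transverse to the $\alpha_i$, with the following
extra data. Each $L_j$ has a marked point away from the crossings and
the arcs, and the word read along $L_j$ from this point equals $r_j$
in $F$. Such links clearly exist. Join the base point to each marked
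point by a \emph{whisker}, which runs in the top face avoiding the
spheres and then descends vertically.

Let $X$ be the exterior of $L$ in $Y$. The whiskers define meridians
$\mu_j$ and framing longitudes $\lambda_j$ in $\pi_1X$. Put
\[
K=\ker(\pi_1X\to F).
\]
This is the normal closure of the meridians, so $K^{\ab}$ is a
$\Z F$--module generated by their classes $[\mu_j]$. It is also
$H_1(\widetilde X)$, where $\widetilde X$ is the preimage of $X$ in
the universal cover of $Y$. Inclusion of the top face gives a
splitting $\sigma\co F\to\pi_1X$.

\subsubsection{The crossing matrix}

To a crossing at which $L_j$ passes under $L_k$ we attach its sign and
an element $h\in F$. The element is the class of the loop which
follows the $j$th whisker, runs along $L_j$ to the crossing, and
returns backwards along $L_k$ and the $k$th whisker. Let $B_{jk}$ be
the sum of the terms $\pm h$ over all these crossings. When $j=k$, add
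also the integer by which the framing of $L_j$ exceeds the blackboard
framing. We call $B=(B_{jk})$ the \emph{crossing matrix}.

Since $D$ is planar, $D\times[0,1]$ lies in $\mathbb{R}^3$, and
$\epsilon(B)$ is the ordinary linking matrix of $L$ there. In
particular $\epsilon(B)$ is symmetric.

Everything depends on the next lemma, and on the fact that the same
matrix $J$ which describes the relators appears, conjugated and
transposed, in its second formula.

\begin{lem}\label{L:relations}
The following hold in $K^{\ab}$, for all $j$ and all $i$
respectively:
\begin{align}
\left[\lambda_j\,\sigma(r_j)^{-1}\right]&=\sum_k B_{jk}\,[\mu_k],
\label{E:long}\\
\sum_j \overline{J_{ji}}\,[\mu_j]&=0.\label{E:sphere}
\end{align}
\end{lem}

\begin{proof}
Raise the blackboard longitude of $L_j$ vertically to the top face,
where it becomes $\sigma(r_j)$. On the way it passes through $L$ once
for each crossing at which $L_j$ is the lower strand. Passing through
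$L_k$ at a crossing with term $\pm h$ contributes a conjugate of
$\mu_k^{\pm1}$ by an element mapping to $h$, whose class is
$\pm h[\mu_k]$. The framing contributes the stated multiple of
$[\mu_j]$. This proves \eqref{E:long}.

The universal cover of $Y$ is divided by the lifts of the spheres into
chambers indexed by $F$. Let $\widetilde S_i$ be the lift of $S_i$
between the chambers $1$ and $x_i$. Lift $L_j$ to a path starting in
the chamber $1$. A letter $x_i$ following a prefix $a$ of the word of
$L_j$ corresponds to a positive crossing of $a\widetilde S_i$, and it
contributes $a$ to $J_{ji}$. A letter $x_i^{-1}$ following $a$
corresponds to a negative crossing of $ax_i^{-1}\widetilde S_i$, and
it contributes $-ax_i^{-1}$. So each point of $L_j\cap S_i$ gives a
term $\pm h$ of $J_{ji}$, where the lifted path crosses
$h\widetilde S_i$ with that sign. Translating by $h^{-1}$, we see that
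the corresponding puncture of $\widetilde S_i$ is surrounded by a
circle of class $\pm h^{-1}[\mu_j]$. These circles together bound the
compact surface $\widetilde S_i\cap\widetilde X$, which proves
\eqref{E:sphere}.
\end{proof}

\subsubsection{Clasps}

Write $E_{jk}$ for the matrix units.

\begin{lem}\label{L:clasp}
If $B$ is the crossing matrix of a relator link, then so are
$B\pm E_{jj}$ and $B\pm(hE_{jk}+h^{-1}E_{kj})$, for any $h\in F$ and
any $j,k$, possibly equal.
\end{lem}

\begin{proof}
The first change is a change of framing. For the second, push a thin
finger out of $L_j$ just after its marked point. Lead it above the
rest of the diagram, along a path representing $h$, and hook its tip
around $L_k$ just after the marked point of $L_k$. Keep the framings
fixed relative to the blackboard. The new components represent the
same elements of $F$, and the terms of the old crossings are
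unchanged. The crossings made by the two sides of the finger come in
pairs with opposite signs and equal elements of $F$, so they cancel in
$B$. The hook consists of two crossings of the same sign, which is
ours to choose. At one of them $L_j$ passes under $L_k$ with element
$h$, and at the other $L_k$ passes under $L_j$ with element $h^{-1}$.
\end{proof}

\subsection{Proof of Theorem \ref{T:tight}}

\subsubsection{Step 1: Make the crossing matrix positive}

If $V$ is a unitary representation of $F$ then matrices over $\Z F$
act on column vectors with entries in $V$. The adjoint of such a
matrix is its conjugate transpose. Its operator norm is at most the
sum of the absolute values of all of its integer coefficients, a bound
which does not depend on $V$.

\begin{lem}\label{L:positive}
There is a relator link whose crossing matrix satisfies
$\epsilon(B)=I$ and
\[
\mathrm{Re}\,\langle Bu,u\rangle\geq\tfrac12\|u\|^2
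\]
for every unitary representation $V$ of $F$ and every $u\in V^m$.
\end{lem}

\begin{proof}
Begin with any relator link. Its linking matrix is symmetric, so Lemma
\ref{L:clasp} with $h=1$ lets us pass to a link whose crossing matrix
$B_0$ has $\epsilon(B_0)=I$. The elements $x_i-1$ generate the
augmentation ideal as a left ideal, so
\[
B_0=I+\sum_i C_i\,(x_i-1)
\]
for some matrices $C_i$ over $\Z F$. Put
$e(u)=\sum_i\|(x_i-1)u\|^2$. There is a constant $C$, independent of
$V$ and of $u$, such that
\[
\left|\langle (B_0-I)u,u\rangle\right|\leq C\,\|u\|\,e(u)^{1/2}
\leq\tfrac12\|u\|^2+\tfrac12C^2e(u).
\]
Choose an integer $n\geq C^2/2$ and set
\[
B=B_0+n\sum_i\left(2-x_i-x_i^{-1}\right)I.
\]
By Lemma \ref{L:clasp} this is again a crossing matrix, and
$\epsilon(B)=I$. Since
$\langle Bu,u\rangle=\langle B_0u,u\rangle+n\,e(u)$, the inequality
follows.
\end{proof}

\subsubsection{Step 2: Perform the surgery}

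Let $M_0$ be the result of surgery on the link of Lemma
\ref{L:positive}. Its fundamental group is $\pi_1X$ modulo the
$\lambda_j$. Killing the $\mu_j$ as well leaves $\Gamma$. So we have
an epimorphism
\[
\rho_0\co\pi_1M_0\to\Gamma
\]
whose kernel is normally generated by the meridians.

Let $V$ be a unitary representation of $\Gamma$, and let $c$ be a
cocycle of $\pi_1M_0$ with values in $V$. Pull $c$ back to $\pi_1X$,
and define $u\in V^m$ and $v\in V^g$ by
\[
u_j=c(\mu_j),\qquad v_i=c(\sigma(x_i)).
\]
By the definition of Fox derivatives,
$c(\sigma(r_j))=\sum_iJ_{ji}v_i$. The group $K$ acts trivially on $V$,
so $c$ induces a map of $\Z F$--modules $K^{\ab}\to V$. Apply this map
to the two formulas of Lemma \ref{L:relations}. Because
$c(\lambda_j)=0$, we obtain
\[
Bu+Jv=0\qquad\text{and}\qquad J^*u=0.
\]
Therefore
\[
\tfrac12\|u\|^2\leq\mathrm{Re}\,\langle Bu,u\rangle
=-\mathrm{Re}\,\langle Jv,u\rangle
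=-\mathrm{Re}\,\langle v,J^*u\rangle=0.
\]
So $c$ vanishes on the meridians, and hence on $\ker\rho_0$. This
shows that $\rho_0$ is tight.

\begin{rem}
No estimate for $v$ in terms of $u$ was needed. That is why $\Gamma$
is not required to have a spectral gap.
\end{rem}

Now suppose that $H_1(\Gamma;\Z)$ is torsion-free, so that every
diagonal entry of the Smith form $\epsilon(J)$ is $0$ or $1$. Since
$\epsilon(B)=I$, Lemma \ref{L:relations} gives the relations
\[
\mu_j+\sum_i\epsilon(J_{ji})\,\sigma(x_i)=0
\qquad\text{and}\qquad
\sum_j\epsilon(J_{ji})\,\mu_j=0
\]
in $H_1(M_0;\Z)$. If the $j$th row of $\epsilon(J)$ is zero then the
first relation kills $\mu_j$. Otherwise $\epsilon(J_{jj})=1$, and the
second relation with $i=j$ kills it. Thus $\rho_0$ induces an
isomorphism on integral first homology.

\subsubsection{Step 3: Make the manifold hyperbolic}

We use the following case of a theorem of Myers
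\cite[Theorem 1.1]{Mye93}. \emph{Let $P$ be a compact orientable
$3$--manifold whose boundary is a sphere. Any pair of disjoint proper
arcs in $P$ is homotopic, relative to the endpoints, to a pair whose
exterior is irreducible, has incompressible boundary, and contains no
essential annulus or torus.}

Remove a ball from $M_0$ and apply this to two arcs parallel to the
boundary. The ball and a neighbourhood of the new arcs form a genus
two handlebody $H\subset M_0$. The map $\pi_1H\to\pi_1M_0$ is trivial,
and the exterior $E$ of $H$ has the properties just listed. The same
procedure in $S^3$ gives a handlebody exterior $Z\subset S^3$ with
these properties. The map $H_1(\partial Z)\to H_1(Z)\cong\Z^2$ is
onto, and its kernel is a Lagrangian direct summand. The mapping class
group acts transitively on such summands. So we can glue $Z$ to $E$
along $\Sigma=\partial E$ in such a way that
\begin{equation}\label{E:lagr}
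\ker\big(H_1(\Sigma)\to H_1(Z)\big)=\ker\big(H_1(\Sigma)\to H_1(H)\big).
\end{equation}
Call the resulting closed manifold $M$.

The surface $\Sigma$ is incompressible and both sides are irreducible,
so $M$ is Haken. An incompressible torus in $M$ could be isotoped
either into one side or so as to meet the sides in essential annuli,
so there is none. Nor is $M$ Seifert fibred, since $\Sigma$ would then
be horizontal and $E$ would be an interval bundle. By Thurston's
hyperbolization theorem for Haken manifolds, $M$ is hyperbolic.

The restriction of $\rho_0$ to $\pi_1E$ is onto $\Gamma$ and is
trivial on $\pi_1\Sigma$. Extend it trivially over $\pi_1Z$ to obtain
$\rho\co\pi_1M\to\Gamma$. Let $c$ be a cocycle of $\pi_1M$ with values
in a unitary representation $V$ of $\Gamma$. On $\pi_1Z$ and on
$\pi_1\Sigma$ it is a homomorphism to $V$. By \eqref{E:lagr} the
latter homomorphism extends over $\pi_1H$, so van Kampen's theorem
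extends $c|_{\pi_1E}$ to a cocycle of $\pi_1M_0$. By Step 2, it agrees
on $\pi_1E$ with $\rho^*c'$ for some cocycle $c'$ of $\Gamma$. In
particular $c$ vanishes on $\pi_1\Sigma$. As
$H_1(\Sigma)\to H_1(Z)$ is onto, $c$ vanishes on $\pi_1Z$ too. Hence
$c=\rho^*c'$, and $\rho$ is tight.

Finally, $H_1(M;\Z)$ and $H_1(M_0;\Z)$ are both the quotient of
$H_1(E;\Z)$ by the image of the subgroup \eqref{E:lagr}. This
completes the proof of Theorem \ref{T:tight}.\qed

\section{$p$--adic Lie groups}\label{S:padic}

In this section we prove Theorem \ref{T:padic}. Let $G$ be a compact
$p$--adic Lie group with Lie algebra $\g$. We use the basic theory of
such groups from \cite{DDMS}. In particular $G$ is topologically
finitely generated and has open Frattini subgroup, so finitely many
topological generators can be found in any dense subgroup.

If $\g$ is not perfect then some open subgroup of $G$ maps onto
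$\Z_p$. In any tower with Galois group $G$ the corresponding cover
would have infinite first homology. This proves one direction.

Assume from now on that $\g$ is perfect. By Theorem \ref{T:criterion}
and Shapiro's lemma, it suffices to find a finitely presented group
$\Lambda$, mapping densely to $G$, such that
\begin{equation}\label{E:goal}
H^1(\Lambda;V)=0
\end{equation}
for every irreducible complex representation $V$ of $G$ with open
kernel.

The radical $\n$ of a perfect Lie algebra is nilpotent. Let $\N$ be
the group obtained by giving $\n$ the Campbell--Hausdorff product.
Take an open normal uniform subgroup of $G$ and intersect its Lie
lattice with $\n$. This gives a closed normal subgroup $N$ of $G$,
which is identified $G$--equivariantly with an open subgroup of $\N$.
The quotient $\Gb=G/N$ has semisimple Lie algebra $\s=\g/\n$. We treat
$\Gb$ first, then find a suitable dense subgroup of $G$, and lastly
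discard all but finitely many of its relations.

\subsection{Step 1: The semisimple quotient}

We need three facts about $S$--arithmetic subgroups of a semisimple
group over a number field $k$, where $S$ is a finite set of places
containing the infinite ones. They are finitely presented \cite{BS76}.
Their images under $k$--isogenies are $S$--arithmetic
\cite[Chapter 5]{PR94}. If every $k$--simple factor has $S$--rank at
least two, then they are FAb, by Margulis' normal subgroup theorem
\cite[Chapter VIII]{Mar91}.

\begin{lem}\label{L:semisimple}
The group $\Gb$ has a dense subgroup $\Gamb$ which is finitely
presented and FAb, and which has the following property. For every
continuous finite dimensional $\Q_p$--representation $W$ of $\Gb$, the
image of $\Gamb$ in $\mathrm{End}(W)$ spans a finite dimensional
vector space over $\Q$.
\end{lem}

\begin{proof}
If $\s=0$, take $\Gamb=\Gb$. Otherwise let $\Omega$ be the field of
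algebraic numbers in $\Q_p$. On any variety over $\Omega$, a smooth
$\Q_p$--point is a limit of $\Omega$--points: approximate its \'etale
coordinates by rational numbers and apply the inverse function
theorem. Since $H^2(\s;\s)=0$, the variety of Lie brackets on the
underlying vector space is smooth at $\s$, and all nearby brackets are
isomorphic to $\s$ over $\Q_p$. Hence $\s=\s_0\otimes_k\Q_p$ for a
semisimple Lie algebra $\s_0$ over a number field $k\subset\Q_p$.

Let $\A$ be the algebraic group $\mathrm{Aut}(\s_0)$. Its identity
component $\A^0$ is semisimple. The map $\Ad\co\Gb\to\A(\Q_p)$ has
finite kernel and open image. Write elements of $\A$ as matrices,
using a basis of $\s_0$ which spans a $\Gb$--invariant $\Z_p$--lattice
in $\s$. Then $\Ad(\Gb)$ has finite index in $\A(\Z_p)$. Choose
finitely many topological generators of $\Ad(\Gb)$ in $\A(\Omega)$,
and enlarge $k$ to contain their entries.

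Let $v$ be the place of $k$ given by $k\subset\Q_p$. Choose a finite
set of places $S$, containing the infinite places but not $v$, such
that the chosen generators lie in $\A(\mathcal{O}_S)$. Include in $S$
two finite places at which $\A^0$ splits. By the facts above,
$\A(\mathcal{O}_S)$ is finitely presented and FAb. It lies in
$\A(\Z_p)$, so its intersection with $\Ad(\Gb)$ has finite index in
it. Let $\Gamb$ be the preimage of this intersection in $\Gb$. It is
dense, finitely presented and FAb.

For the last property let $\widetilde\A$ be the simply connected cover
of $\A^0$. The action of $\s$ on $W$ integrates to an algebraic
representation $\tau$ of $\widetilde\A$ over $\Q_p$. A sufficiently
small compact open subgroup $U$ of $\widetilde\A(\Q_p)$ is identified
with an open subgroup of $\Gb$, and its two actions on $W$ agree.
Under this identification $U\cap\widetilde\A(\mathcal{O}_S)$ is
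commensurable with $\Gamb$. Over an algebraic closure of $\Q_p$, the
representation $\tau$ is conjugate to one defined over a number field.
So a subgroup of finite index in $\Gamb$ acts, in a suitable basis, by
matrices over a number field. Its rational span is finite dimensional,
and hence so is that of $\Gamb$.
\end{proof}

\subsection{Step 2: A dense subgroup of $G$}

\begin{lem}\label{L:dense}
There is a finitely generated dense subgroup $\Gamma$ of $G$, with
image $\Gamb$ in $\Gb$, such that $K=\Gamma\cap N$ has the following
properties.
\begin{enumerate}
\item $K$ is dense in $N$.
\item $K^{\ab}\otimes\Q$ is finite dimensional.
\item If $V$ is a complex representation of $\Gb$ with open kernel,
then every $\Gamma$--equivariant $\Q$--linear map
$K^{\ab}\otimes\Q\to V$ is zero.
\end{enumerate}
\end{lem}

\begin{proof}
Form the group
\[
\widehat G=(\N\rtimes G)\big/\{(y^{-1},y): y\in N\}.
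\]
It contains $G$ as an open subgroup and $\N$ as a closed normal
subgroup, with $G\cap\N=N$ and $\widehat G/\N=\Gb$. For a continuous
finite dimensional $\Q_p$--representation $T$ of $\Gb$, Lazard's
theorem \cite[V.2.4.10]{Laz65} identifies the continuous cohomology
$H^2(\Gb;T)$ with $H^2(\s;T)^{\Gb}$, and this is zero by Whitehead's
lemma. Working down the lower central series of $\N$, we obtain a
continuous splitting $\widehat G=\N\rtimes\Gb$.

Continuous finite dimensional representations of open subgroups of
$\Gb$ are completely reducible, by Weyl's theorem and averaging. Let
$W$ be a $\Gb$--invariant complement to $[\n,\n]$ in $\n$. Since $\g$
is perfect, $\s$ kills no non-zero vector of $W$. By Lemma
\ref{L:semisimple} there is a finite dimensional $\Gamb$--invariant
$\Q$--subspace $W_0\subset W$ which contains a $\Q_p$--basis of $W$.
It generates a finite dimensional Lie algebra $\n_0$ over $\Q$, which
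is dense in $\n$. Let $\N_0\subset\N$ be the corresponding subgroup.

The fibre of $G$ over an element $\gamma\in\Gamb$ is a non-empty open
subset of $\N\gamma$, so it meets $\N_0\gamma$. Lift a finite set of
generators of $\Gamb$ to $G\cap(\N_0\rtimes\Gamb)$ in this way. Add
finitely many elements of $N\cap\N_0$ which generate $N$ topologically
and whose logarithms span $\n_0$. Let $\Gamma$ be the group generated
by all of these. It is dense in $G$, and (1) holds. The group $K$ lies
in $\N_0$ and its logarithms span $\n_0$, so $\N_0$ is its Malcev
completion. Therefore
\[
K^{\ab}\otimes\Q\cong\n_0/[\n_0,\n_0],
\]
which is a quotient of $W_0$. This gives (2).

For (3), let $U\subset\Gb$ be the kernel of the action on $V$, and put
$\Delta=\Gamb\cap U$. It is enough to show that the coinvariants of
$\Delta$ in $W_0$ vanish. Let $\mathcal{A}$ be the image of $\Q\Delta$
in $\mathrm{End}(W)$, a finite dimensional $\Q$--algebra. Since
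$\Delta$ is dense in $U$, the $\Q_p$--span of $\mathcal{A}$ is that of
the image of $U$, which is a semisimple algebra. A nilpotent ideal of
$\mathcal{A}$ would span a nilpotent ideal there. So $\mathcal{A}$ is
semisimple, and the coinvariants of $\Delta$ in $W_0$ are isomorphic
to its invariants. An invariant vector is fixed by $U$, hence killed
by $\s$, hence zero.
\end{proof}

\subsection{Step 3: Finitely many relations suffice}

We record a well-known vanishing statement.

\begin{lem}\label{L:nilpotent}
If $P$ is a nilpotent group and $V$ is a finite dimensional unitary
representation with $V^P=0$, then $H^1(P;V)=0$.
\end{lem}

\begin{proof}
We may assume that $V$ is irreducible. For a cocycle $c$, a central
element $z$ and any $a\in P$ we have $(z-1)c(a)=(a-1)c(z)$. If some
central $z$ acts by a scalar other than $1$, this shows that $c$ is a
coboundary. Otherwise it shows that $c(z)\in V^P=0$. Then $c$ descends
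to the quotient of $P$ by its centre, and we induct on the class.
\end{proof}

Write $\Gamma$ as a quotient of a free group $F$ with finite basis
$\mathcal{X}$, and let $\widetilde K\subset F$ be the preimage of $K$.
As $F/\widetilde K=\Gamb$ is finitely presented, $\widetilde K$ is the
normal closure of a finite set $\mathcal{B}$. Enlarge $\mathcal{B}$
within $\widetilde K$, keeping it finite, so that its image generates
$N$ topologically and spans $K^{\ab}\otimes\Q$. Put
\[
\mathcal{C}=\mathcal{B}\cup\bigcup_{x\in\mathcal{X}}x\mathcal{B}x^{-1}.
\]
Let $\Lambda$ be the quotient of $F$ by the following finite set of
relations, all of which hold in $\Gamma$.
\begin{itemize}
\item[(a)] For each $x\in\mathcal{X}$, the image of
$\mathcal{B}\cup x\mathcal{B}x^{-1}$ generates a nilpotent, and hence
finitely presented, subgroup of $K$. Impose a finite set of defining
relations for it on these generators.
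\item[(b)] The kernel of the map $\Z^{\mathcal{C}}\to K^{\ab}$ is
finitely generated. Each of its generators gives a word in
$\mathcal{C}$ which is equal in $\Gamma$ to an element of
$[\widetilde K,\widetilde K]$. Impose this equality.
\end{itemize}
The map $\Lambda\to\Gamma\subset G$ has dense image. We now verify
\eqref{E:goal}. Since $N$ is normal and $V$ is irreducible, either
$V^N=0$ or $N$ acts trivially. Let $c$ be a cocycle of $\Lambda$ with
values in $V$.

Suppose first that $V^N=0$. Let $P$ and $P_x$ be the subgroups of
$\Lambda$ generated by $\mathcal{B}$ and by
$\mathcal{B}\cup x\mathcal{B}x^{-1}$. They are nilpotent by (a). Both
$P$ and $xPx^{-1}$ map densely to $N$, so neither fixes a non-zero
vector. By Lemma \ref{L:nilpotent} we may subtract a coboundary and
assume that $c$ vanishes on $P$. By the same lemma $c|_{P_x}$ is the
coboundary of a vector. That vector is fixed by $P$, so $c$ vanishes
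on $P_x$. Now \eqref{E:conj} shows that $c(x)$ is fixed by $xPx^{-1}$,
so $c(x)=0$. This holds for every generator $x$, and so $c=0$.

Suppose next that $N$ acts trivially. Let $K'$ be the image of
$\widetilde K$ in $\Lambda$. Then $c|_{K'}$ is an equivariant
homomorphism to the torsion-free group $V$. By (b), every rational
linear relation among the classes $[b]\in K^{\ab}\otimes\Q$, for
$b\in\mathcal{C}$, also holds among the vectors $c(b)$. So there is a
$\Q$--linear map
\[
f\co K^{\ab}\otimes\Q\to V\qquad\text{with}\qquad f([b])=c(b)
\ \text{ for all }b\in\mathcal{C}.
\]
For $x\in\mathcal{X}$ and $b\in\mathcal{B}$ we have
$f(x[b])=c(xbx^{-1})=xf([b])$. Since $\mathcal{B}$ spans, $f$ is
equivariant, and Lemma \ref{L:dense} gives $f=0$. Thus $c$ vanishes on
$\mathcal{B}$, and it descends to $\Lambda/K'=\Gamb$. The kernel of
the action of $\Gamb$ on $V$ has finite index, and therefore finite
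abelianization. Restriction to it is injective on $H^1(\Gamb;V)$, so
this group is zero and $c$ is a coboundary.

This establishes \eqref{E:goal}, and with it Theorem
\ref{T:padic}.\qed

\section{Loose ends}\label{S:loose}

\subsection{An FAb group which does not occur}

The Galois group of a tower of rational homology spheres must be
topologically finitely generated and FAb. For $p$--adic Lie groups
Theorem \ref{T:padic} says that this is enough. In general it is not.

\begin{prop}
There is a topologically finitely generated FAb profinite group which
is not the Galois group of any tower of rational homology spheres.
\end{prop}

\begin{proof}
For $n\geq5$ choose a prime $q_n>n^{n!}$. Let $T_n$ be the subspace of
$\mathbb{F}_{q_n}^n$ on which the coordinates sum to zero. It is a
non-trivial irreducible module for the alternating group $A_n$. The
group $G_n=T_n\rtimes A_n$ is perfect, is generated by three elements,
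and has $A_n$ as its only simple quotient. Let $G=\prod_nG_n$. By
Goursat's lemma, a closed subgroup which maps onto every factor is all
of $G$, so $G$ has three topological generators. Every open subgroup
contains the product of all but finitely many factors, which is open
and topologically perfect. Hence $G$ is FAb.

Suppose that $\Lambda\to G$ has dense image, where $\Lambda$ has a
finite presentation with $g$ generators and with relators of length at
most $\ell$, for some $\ell\geq1$. The abelianization of a subgroup of
index $d$ is presented by an integer matrix with at most $gd$ columns,
whose rows have length at most $\ell$. If this abelianization is
finite, then Hadamard's inequality bounds its order by $\ell^{gd}$.
But the kernel of $\Lambda\to A_n$ has index $n!/2$ and maps onto
$T_n$. For large $n$ its abelianization must therefore be infinite.
\end{proof}

\subsection{Regular covers of integer homology spheres}

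The next statement is the version for homology spheres of the theorem
of Bartel and Page \cite{BP19}.

\begin{cor}
Let $G$ be a finite group and let $W$ be a finite dimensional
$\Q G$--module. Some hyperbolic integer homology sphere has a
connected regular cover $\widetilde M$ with deck group $G$ and with
$H_1(\widetilde M;\Q)\cong W$ if and only if $G$ is perfect and
$W^G=0$. The first Betti numbers of finite regular covers of integer
homology spheres are exactly the non-negative integers other than $1$,
$2$ and $3$.
\end{cor}

\begin{proof}
For any integer homology sphere $M$ the conditions are necessary,
because $G$ is a quotient of $\pi_1M$ and $W^G\cong H_1(M;\Q)$.
Conversely, let $\mathcal{I}$ be the augmentation ideal of $\Z G$. As
$G$ is perfect, $\mathcal{I}^2=\mathcal{I}$. Take any invariant
lattice $T_0\subset W$ and put $T=\mathcal{I}T_0$. This is again a
lattice in $W$, since $W^G=0$, and $\mathcal{I}T=T$. So
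$\Gamma=T\rtimes G$ is perfect and finitely presented. Apply Theorem
\ref{T:tight} to $\Gamma$, and Lemma \ref{L:betti} to $\Delta=T$.

Taking $W=0$, or the $n$--dimensional standard representation of
$A_{n+1}$ for $n\geq4$, realizes the stated Betti numbers. Finite
subgroups of $GL_3(\Q)$ have order dividing $48$ and so are solvable.
A perfect finite group therefore acts trivially on any $W$ of
dimension at most three, which excludes $1$, $2$ and $3$.
\end{proof}

\subsection{$L^2$--Betti numbers}

So far we have applied tightness only to finite dimensional
representations. Now let $\widetilde M$ be the regular cover of a
closed $3$--manifold given by an epimorphism $\pi_1M\to\Gamma$ onto an
infinite group. Evaluation on generators makes
$Z^1(\pi_1M;\ell^2\Gamma)$ into a Hilbert $\Gamma$--module, and the
closure of the coboundaries has von Neumann dimension one. With
Poincar\'e duality this gives (see \cite[Chapter 1]{Luc02})
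\begin{equation}\label{E:l2}
b_0^{(2)}=b_3^{(2)}=0,\qquad
b_1^{(2)}=b_2^{(2)}=\dim_\Gamma Z^1(\pi_1M;\ell^2\Gamma)-1
\end{equation}
for the $L^2$--Betti numbers of $\widetilde M$.

\begin{cor}
\begin{enumerate}
\item A finitely presented group $\Gamma$ is the deck group of an
$L^2$--acyclic connected regular cover of a closed hyperbolic
$3$--manifold if and only if $\Gamma$ is infinite and
$b_1^{(2)}(\Gamma)=0$.
\item Every real number $t\geq0$ is the first $L^2$--Betti number of a
connected regular cover of a closed hyperbolic $3$--manifold.
\end{enumerate}
\end{cor}

\begin{proof}
(1) A finite cover has $b_0^{(2)}>0$. For infinite $\Gamma$ we have
$b_1^{(2)}(\Gamma)=\dim_\Gamma Z^1(\Gamma;\ell^2\Gamma)-1$. Pulling
back cocycles is always injective, and it is bijective for the tight
epimorphism of Theorem \ref{T:tight}. Now use \eqref{E:l2}.

(2) Grabowski \cite{Gra14} and Pichot--Schick--\.Zuk \cite{PSZ15},
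building on work of Austin \cite{Aus13}, proved that for each $t\geq0$
there are a finitely generated group $\Gamma_0$ and a matrix $A$ over
$\Z\Gamma_0$, with $n$ columns say, whose kernel in
$(\ell^2\Gamma_0)^n$ has dimension $t$. Put
$\Gamma=\Gamma_0\times\Z$. Dimension is preserved by induction, so the
kernel of $A$ in $(\ell^2\Gamma)^n$ has dimension $t$ too.

Let $F$ be a finitely generated free group mapping onto $\Gamma_0$,
and let $z$ generate the factor $\Z$ of $F\times\Z$. A cocycle
$c\co F\times\Z\to\ell^2\Gamma$ satisfies $(z-1)c(a)=(a-1)c(z)$. Since
$z-1$ is injective on $\ell^2\Gamma$, it is determined by $c(z)$. So
$Z^1(F\times\Z;\ell^2\Gamma)$ has dimension at most one, and exactly
one because it contains the coboundaries.

Lift the entries of $A$ to elements $\sum_h a_{jk}(h)\,h$ of $\Z F$.
Let $\Lambda$ be obtained from $F\times\Z$ by adding generators
$y_1,\ldots,y_n$ and, for each row $j$, the relator
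\[
\prod_{k,h}\left(h\,y_k\,h^{-1}\right)^{a_{jk}(h)},
\]
with the factors in any order. Map $\Lambda$ onto $\Gamma$ by sending
each $y_k$ to $1$. For a cocycle, the new relators say precisely that
the vector $(c(y_k))_k$ lies in $\ker A$. Hence
\[
Z^1(\Lambda;\ell^2\Gamma)=Z^1(F\times\Z;\ell^2\Gamma)\oplus\ker A
\]
has dimension $1+t$. Apply Theorem \ref{T:tight} to $\Lambda$. By
tightness and \eqref{E:l2}, the cover given by
$\pi_1M\to\Lambda\to\Gamma$ has $b_1^{(2)}=t$.
\end{proof}

In dimensions one and two, the $L^2$--Betti numbers of a regular cover
of a closed manifold are always rational.

\end{document}
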